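\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[H\'enon limits and entropy in the isosceles problem]{H\'enon limits and topological entropy in the spatial isosceles three-body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Marco asked whether the flow on the compact energy surfaces of the spatial isosceles three-body problem has positive topological entropy. We prove that it does for an open and dense set of masses and energies outside the two instability tongues of the Euler orbit. For all but countably many mass ratios $\alpha\geq 12$, this gives an open and dense subset of all compact energy levels. No parameter is assumed to be small. The horseshoes come from resonances of the Euler orbit, where the splitting of separatrices is exponentially small, but the proof does not estimate this splitting. We continue each resonance to complex masses and energies, until the return map is close to a polynomial automorphism of $\C^2$. A local form of Ushiki's theorem then excludes saddle connections.
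\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

In the spatial isosceles three-body problem, two equal masses revolve in symmetric positions about a line on which the third mass travels. For mass ratio $\alpha>0$ and angular momentum $\varpi>0$, the reduced Hamiltonian is
\begin{equation}\label{Ham}
H=\frac{p_r^2+p_z^2}{2}+\frac{\varpi^2}{2r^2}-\frac1r-\frac{4}{\alpha\sqrt{r^2+(1+2\alpha)z^2}}.
\end{equation}
Following \cite{HLOQS}, we scale the energy to $-1$ and use the parameters
$$
\beta=(1+4/\alpha)^{-1}\in(0,1),\qquad \fe=\sqrt{1-2\varpi^2\beta^2}\in(0,1).
$$
Thus $\beta$ fixes the masses, and varying $\fe$ amounts to varying the energy at fixed angular momentum. The energy surface $\fM=H^{-1}(-1)$ is compact exactly when $\beta^2+\fe^2<1$, and it is then a three-sphere free of collisions. Marco \cite[Problem 6]{ACS} asked whether the flow on this sphere has positive topological entropy.

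The classical chaotic motions of this problem, found by Sitnikov, Alekseev and Moser (see \cite{Moser}) and by Moeckel \cite{Moeckel}, pass close to infinity or to triple collision. On the compact surfaces, the literature has concentrated on periodic orbits and surfaces of section \cite{GLS,HLOSY,SS}. Hu, Liu, Ou, Qiao and Salom\~ao \cite{HLOQS} showed that every compact $\fM$ carries infinitely many periodic orbits, and presented this as a first step towards Marco's question. Hu, Ou, Qiao and Yang \cite{HOQY} extended their theorem to a larger class of potentials. Horseshoes exist near generic elliptic points \cite{Zehnder} and for generic Reeb flows \cite{CDHR}, but such results say nothing about a given two-parameter family.

We work near the Euler orbit $\zeta_e=\fM\cap\{z=p_z=0\}$. Its rotation number $\rho_{\beta,\fe}>2$ is one plus the rotation number of the Hill equation
\begin{equation}\label{Hill}
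x''+\Big(1+\frac{7\beta}{1+\fe\cos\varphi}\Big)x=0.
\end{equation}
The sets $\{\rho_{\beta,\fe}=j+1/2\}$, $j\in\Z$, are the \emph{instability tongues}. Outside them, the multipliers of $\zeta_e$ lie on the unit circle. Our goal is to answer Marco's question for an open and dense set of parameters outside the tongues. A \emph{horseshoe} means a compact hyperbolic set on which an iterate of a return map is conjugate to the full shift on two symbols.

When $\rho_{\beta,\fe}$ crosses a rational number, a chain of islands may bifurcate from $\zeta_e$. The splitting of its separatrices is exponentially small. Splittings of this kind are governed by Stokes constants \cite{Gelfreich}, which depend analytically on parameters (see for instance \cite{Gaivao}). In concrete systems their non-vanishing is often established by computer \cite{BCGG}. Our first result is a criterion which avoids these constants.

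Let $p/q$ be a reduced fraction with $q\geq6$, and let $\mu_0=e^{2\pi ip/q}$. An area-preserving germ of $(\C^2,0)$ with multipliers $\mu_0^{\pm1}$ has a Birkhoff normal form
\begin{equation}\label{NF}
\tilde X=\mu_0Xe^{i\omega(XY)}+c_-Y^{q-1}+O_q,\qquad
\tilde Y=\mu_0^{-1}Ye^{-i\omega(XY)}+c_+X^{q-1}+O_q,
\end{equation}
where $\omega(I)=aI+\cdots$ is a polynomial and $O_q$ denotes terms of degree at least $q$. The conditions $a\neq0$ and $c_+c_-\neq0$ are open and independent of the coordinates. We say that a compact set $N$ \emph{isolates} $f$ if $f$ is holomorphic and injective near $N$, and no full orbit contained in $N$ meets $\partial N$.

\begin{thm}\label{thm1}
Let $f_\lambda$ be a holomorphic family of germs of $(\C^2,0)$, parametrized by a complex surface $\Lambda$ and preserving a holomorphic family of area forms. Let $\Delta(\lambda)=\operatorname{tr}Df_\lambda(0)$, let $\Gamma$ be an irreducible component of the curve $\Delta=2\cos(2\pi p/q)$, and let $\beta:\Lambda\to\C$ be holomorphic and non-constant on $\Gamma$. Suppose that an open subset of $\Lambda$ has coordinates $(\beta,\fe)$, that the maps and forms are real for real $(\beta,\fe)$, and that $\Gamma$ contains an arc $\mathcal I$ of real points on which $d\Delta\neq0$. Assume that:
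\begin{itemize}
\item[(i)] $a\neq0$ at some point of $\Gamma$;
\item[(ii)] $c_+c_-\neq0$ at some point of $\Gamma$;
\item[(iii)] there is a compact neighborhood $N$ of $0$ which isolates an extension of $f_\lambda$, for every $\lambda$ in an open subset of $\Lambda$ meeting $\Gamma$.
\end{itemize}
Then all but countably many $(\beta_0,\fe_0)\in\mathcal I$ have the following property. For every neighborhood $\mathcal U$ of $0\in\R^2$, there are real $\fe$ arbitrarily close to $\fe_0$ such that $f_{\beta_0,\fe}$ has a horseshoe in $\mathcal U$.
\end{thm}

Ushiki \cite{Ushiki} proved that a real map which extends to an automorphism of $\C^2$ has no saddle connections; see \cite{Oliveira} for an application to the standard map. The proof of Theorem \ref{thm1} uses a local version of his argument, which is stable under perturbation. The three hypotheses may be checked at different points of $\Gamma$, far from the real parameters.

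The return map of $\zeta_e$ extends to a family $f_\lambda$ of this kind, see Section \ref{sec:return}. For $\rho>2$ with $2\rho\notin\Z$, let $\Gamma_\rho$ be the irreducible component of $\{\Delta=2\cos2\pi\rho\}$ which contains the real curve $\{\rho_{\beta,\fe}=\rho\}$. Our second result finds polynomial automorphisms at the ends of $\Gamma_\rho$. In coordinates $(a_-,a_+)$ on $\C^2$, define
\begin{equation}\label{MC}
M_\sigma(S)=\frac1{\sin\pi\sigma}\begin{pmatrix}1&-S^2\cos\pi\sigma\\ S^{-2}\cos\pi\sigma&-1\end{pmatrix},\qquad
C_n(a_-,a_+)=(a_-,\,a_++a_-^n).
\end{equation}

\begin{thm}\label{thm2}
Let $\rho>2$ with $2\rho\notin\Z$, and let $n\neq7$ be an odd prime. Put $\sigma_n=\frac12-\frac1{n+1}$, and define $S_n\in(0,1)$ by $S_n^{-1}-S_n=2|\sin\pi\rho|\tan\pi\sigma_n$. Then there are points $\lambda_j\in\Gamma_\rho$ such that, after linear changes of coordinates, the germs $f_{\lambda_j}$ extend to balls exhausting $\C^2$ and converge locally uniformly to
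$$
F_n=M_{\sigma_n}(1)\circ C_n^{-1}\circ M_{\sigma_n}(S_n)\circ C_n .
$$
\end{thm}

To prove this, we describe $\Gamma_\rho$ by an explicit equation, using a plumbing construction of projective structures on the four-punctured sphere (compare \cite{Kra}). We then follow $\Gamma_\rho$ towards a resonant node on the triple collision manifold. The last step resembles the rescaling to H\'enon maps near homoclinic tangencies \cite{GTS}.

Together, Theorems \ref{thm1} and \ref{thm2} give our main result. Write $\mathcal S_\beta=\{\fe\in(0,1):\rho_{\beta,\fe}\notin\frac12+\Z\}$.

\begin{thm}\label{thm3}
There is a countable set $\mathcal B\subset(0,1)$ such that the following hold for every $\beta\in(0,1)\setminus\mathcal B$.
\begin{itemize}
\item[(i)] For $\fe$ in an open and dense subset of $\mathcal S_\beta$, the energy surface $\fM$ contains a horseshoe.
\item[(ii)] For $\fe$ in a residual subset of $\mathcal S_\beta$, every neighborhood of $\zeta_e$ in $\fM$ contains a horseshoe.
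\end{itemize}
\end{thm}

\begin{cor}\label{cor1}
The flow on $\fM$ has positive topological entropy for $(\beta,\fe)$ in an open and dense subset of
$$
\{(\beta,\fe)\in(0,1)^2:\ \beta^2+\fe^2<1,\ \rho_{\beta,\fe}\neq\tfrac52,\tfrac72\}.
$$
For each $\beta\notin\mathcal B$, the entropy is positive on an open and dense subset of $(0,\sqrt{1-\beta^2})$ with at most two intervals removed. These intervals stay away from $\fe=0$. If $\beta\geq3/4$, that is, $\alpha\geq12$, no interval is removed.
\end{cor}

On these energy surfaces the number of periodic orbits grows at least exponentially with the period. In case (ii) of Theorem \ref{thm3}, no connected neighborhood of $\zeta_e$ in $\fM$ carries a non-constant real-analytic first integral, see \cite[Chapter III]{Moser}.

\begin{rem}
We do not settle Marco's question for every parameter. The method does not apply inside the two tongues. We also do not show that $\mathcal B$ is empty, or that the open and dense sets have full measure.
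\end{rem}

\section{Proof of Theorem \ref{thm1}}

We start with the local form of Ushiki's theorem.

\begin{lem}\label{lem:Ushiki}
Suppose that $N$ isolates $f$, and let $K$ be the union of the full orbits contained in $N$. If $P,P'\in K$ are saddle periodic points, then $K\cap W^u(P)\cap W^s(P')$ is countable.
\end{lem}

\begin{proof}
The set $K$ is a compact subset of $\operatorname{int}N$. Let $f^q$ fix $P$ and $P'$, and let $\psi^u$ be a local parametrization of $W^u(P)$ with $f^q\psi^u(\xi)=\psi^u(\chi\xi)$, $|\chi|>1$. Let $\Omega^u\subset\C$ be the open set of those $\xi$ for which, when $j$ is large, the first $qj$ iterates of $\psi^u(\chi^{-j}\xi)$ lie in $\operatorname{int}N$. The functional equation extends $\psi^u$ to an injective holomorphic map $\Omega^u\to N$. Define $\psi^s:\Omega^s\to N$ for $P'$ in the same way, and put
$$
Z=\{(\xi,\xi')\in\Omega^u\times\Omega^s:\psi^u(\xi)=\psi^s(\xi')\}.
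$$
This set parametrizes $K\cap W^u(P)\cap W^s(P')$. It is closed in $\C^2$. Indeed, along a convergent sequence in $Z$ one can use the same $j$, and the finite orbit segments involved lie in $K$. Their limits therefore lie in $K\subset\operatorname{int}N$. Thus $Z$ is an analytic subset of $\C^2$ on which both projections are injective.

If $Z$ is uncountable, it has a one-dimensional irreducible component. This is the graph of a holomorphic function $\phi$ on a domain $V\subset\C$. Since the graph is closed, setting $\phi=\infty$ off $V$ gives a continuous map $\C\to\mathbb P^1$. By Rad\'o's theorem, a continuous function which is holomorphic off its zero set is holomorphic. Applying this to $1/\phi$, we see that $\phi$ is meromorphic, so $\C\setminus V$ is discrete. The bounded map $\psi^u|_V$ then extends to $\C$ and is constant, which contradicts injectivity.
\end{proof}

We also use the following consequence of \cite{BW} and \cite{Katok}.

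\begin{thm}[Burns--Weiss, Katok]\label{thm:BWK}
Let $P_0,\dots,P_q=P_0$ be hyperbolic periodic points of a smooth surface diffeomorphism. If $W^u(P_j)$ crosses $W^s(P_{j+1})$ topologically for every $j$, then every neighborhood of this heteroclinic cycle contains a compact invariant set of positive entropy, and hence a horseshoe.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm1}]
Remove from $\Gamma$ the points at which $d\Delta\wedge d\beta$, $ac_+c_-$, or the entry $(Df_\lambda(0))_{12}$ vanishes. None of these vanishes identically; the last one is non-zero on $\mathcal I$, where the matrix is real and elliptic. The remaining set $\Gamma^*$ is a connected Riemann surface with countable complement.

Suppose that the conclusion fails. Then there are $\mathcal U$, $\epsilon_0>0$ and an uncountable set $\mathcal E\subset\mathcal I\cap\Gamma^*$ such that $f_{\beta_0,\fe}$ has no horseshoe in $\mathcal U$ whenever $(\beta_0,\fe_0)\in\mathcal E$ and $|\fe-\fe_0|<\epsilon_0$. Let $\lambda_0\in\mathcal E$ be an accumulation point of $\mathcal E$, and let $\lambda_1\in\Gamma^*$ lie in the open set of (iii). Choose a closed topological disk in $\Gamma^*$ whose interior $D$ contains $\lambda_0$ and $\lambda_1$. Below, \emph{real} $\lambda$ means $\lambda\in\mathcal I$ close to $\lambda_0$.

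\smallskip
\textbf{Step 1: reduction to a pendulum.} For $\lambda\in D$ and small $\delta\in\C$, there is a unique parameter near $\lambda$ with the same value of $\beta$ and with multiplier $\mu=\mu_0e^{i\delta}$. Call the corresponding map $f$. Use the eigenvectors $(f_{12},\mu^{\pm1}-f_{11})$ of $Df(0)=(f_{ij})$, pass to Darboux coordinates, and remove the non-resonant terms by Birkhoff's procedure. This puts $f$ in the form \eqref{NF}, now with $\omega(I)=\delta+aI+\cdots$. Everything is holomorphic in $(\lambda,\delta)$. For real $\lambda$ and $\delta$, the real plane is $Y=\bar X$, the polynomial $\omega$ is real, and $c_-=\bar c_+$.

For small $\varrho\in\C$, choose $\delta=O(\varrho^2)$ so that $\omega(\varrho^2)=0$. From now on $a,c_\pm$ denote the values at $\delta=0$. Since $D$ is simply connected, there are holomorphic functions $c$ and $\vartheta_0$ on $D$ with
$$
c^2=4c_+c_-,\qquad 2i\mu_0c_+e^{iq\vartheta_0}=c,
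$$
such that $ac>0$ and $\vartheta_0\in\R$ for real $\lambda$. For small $h>0$, define $\varrho=(h^2/ac)^{1/q}$, using the branch which is positive for real $\lambda$. Introduce coordinates $(\vartheta,J)$ by
$$
X=\varrho e^{i(\vartheta+\vartheta_0)},\qquad XY=\varrho^2+hJ/a.
$$
From \eqref{NF} we obtain
$$
\tilde X/X=\mu_0e^{i\omega(XY)}\big(1+O(\varrho^{q-2})\big),\qquad
\tilde X\tilde Y=XY+\mu_0c_+X^q+\mu_0^{-1}c_-Y^q+O(\varrho^{q+1}).
$$
As $q\geq6$, this gives
\begin{equation}\label{pend}
\tilde\vartheta=\vartheta+2\pi p/q+hJ+O(h^{1+2/q}),\qquad \tilde J=J+h\sin q\vartheta+O(h^{1+2/q}),
\end{equation}
uniformly for $\lambda\in D$, $|\im\vartheta|\leq1$ and $|J|\leq3$.

Let $g=f^q$. By the implicit function theorem, $g$ has fixed points $P_j$ near $(2\pi j/q,0)$, and $f(P_j)=P_{j+p}$. As $h\to0$, the maps $g^{\lfloor1/(qh)\rfloor}$ converge to the time-one map of the pendulum $\dot\vartheta=J$, $\dot J=\sin q\vartheta$, uniformly on a complex neighborhood of its separatrices. Apply the stable manifold theorem with parameters to these maps. For small $h$, the $P_j$ are saddles, and $W^u(P_0)$ and $W^s(P_1)$ contain graphs
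$$
J=J^u(\vartheta;\lambda,h)\quad\text{and}\quad J=J^s(\vartheta;\lambda,h)
$$
over a fixed complex disk centered at $\vartheta=\pi/q$. Both functions are holomorphic in $(\vartheta,\lambda)$ and tend to $2q^{-1/2}\sin(q\vartheta/2)$ as $h\to0$. The backward orbit of the first graph and the forward orbit of the second stay within $O(\varrho)$ of the origin.

\smallskip
\textbf{Step 2: real parameters.} We claim that if $\lambda$ is real, $h$ is small and $J^u\not\equiv J^s$, then $f$ has a horseshoe in $\mathcal U$.

Let $l$ be the real path which follows $W^u(P_0)$ from $P_0$ to the line $\vartheta=\pi/q$, moves along this line to $W^s(P_1)$, and follows $W^s(P_1)$ to $P_1$. The chain $l+f(l)+\dots+f^{q-1}(l)$ is a cycle. Since $f$ preserves area on a disk, a primitive of the area form has equal integrals over this cycle and over its image. Its integral over $g(l)-l$ is therefore zero.

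Now $g(l)-l$ bounds the region between the two graphs, cut off by the line $\vartheta=\pi/q$ and its image under $g$. By \eqref{pend}, this image is almost vertical and lies to the right of the line. If the analytic function $J^u-J^s\not\equiv0$ did not change sign, the region would have non-zero signed area. Hence $W^u(P_0)$ crosses $W^s(P_1)$. Applying powers of $f$, we see that $W^u(P_j)$ crosses $W^s(P_{j+1})$ for every $j$. The claim follows from Theorem \ref{thm:BWK}.

\smallskip
\textbf{Step 3: continuation.} Fix a sufficiently small $h>0$. By Step 2, $J^u\equiv J^s$ for all $\lambda\in\mathcal E$ near $\lambda_0$. By the identity theorem, this holds for all $\lambda\in D$, and in particular for $\lambda_1$. For $\lambda=\lambda_1$ the set $N$ isolates $f$, because $\delta$ is small. The common graph consists of heteroclinic points whose full orbits stay in $N$. This contradicts Lemma \ref{lem:Ushiki}.
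\end{proof}

\section{Proof of Theorem \ref{thm2}}

We need the following facts about \eqref{Hill}, considered for all $\beta>0$. Item (i) is recorded in \cite[Proposition 2.1]{HLOQS} and comes from \cite{HLOSY,HOT}. Item (ii) is \cite[Theorem 1.1]{HLOQS}.

\begin{prop}\label{prop:known}
The continuous function $\rho_{\beta,\fe}$ has the following properties.
\begin{itemize}
\item[(i)] It is non-decreasing in $\beta$. If $\rho>2$ and $2\rho\notin\Z$, then $\{\rho_{\beta,\fe}=\rho\}$ is the graph of a real-analytic function $\beta(\fe)$, $\fe\in[0,1)$. As $\fe\to1$, this function tends to $0$ if $\rho<5/2$, and to $1/56$ if $\rho>5/2$.
\item[(ii)] For $\beta\in(0,1)$ it is non-decreasing in $\fe$, and $\rho_{\beta,\fe}>\rho_{\beta,0}=1+\sqrt{1+7\beta}$ for $\fe>0$.
\end{itemize}
\end{prop}

As for any Hill equation with a positive weight, $\partial_\beta\Delta\neq0$ where $|\Delta|<2$. The curves in (i) therefore consist of smooth points of the complex level sets of $\Delta$, and each lies in a unique irreducible component.

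\subsection{The return map for complex parameters}\label{sec:return}

Put $b=1+2\alpha=(1+7\beta)/(1-\beta)$ and
$$
u=\frac{\varpi^2\beta}{r},\quad v=-\varpi\beta p_r,\quad x=\frac{\sqrt b\,z}{r},\quad y=\varpi\beta\sqrt b\,p_z,\quad W(x)=\beta+\frac{1-\beta}{\sqrt{1+x^2}}.
$$
In the time $d\theta=\varpi r^{-2}dt$, Hamilton's equations and the relation $H=-1$ read
\begin{gather*}
u'=v,\qquad v'=W+xW_x-u,\qquad x'=(y+xv)/u,\qquad y'=bW_x,\\
v^2+(u-W)^2=R^2,\qquad R:=(W^2-y^2/b+\fe^2-1)^{1/2}.
\end{gather*}
Here $bW_x=-(1+7\beta)x(1+x^2)^{-3/2}$, and $R=\fe$ at $x=y=0$. Near $\zeta_e$, parametrize $\fM$ by $(\varphi,x,y)$, where $u=W+R\cos\varphi$ and $v=-R\sin\varphi$. Then $\varphi'=\Theta$ and
\begin{equation}\label{sys}
\frac{dx}{d\varphi}=\frac{y+xv}{u\,\Theta},\qquad \frac{dy}{d\varphi}=\frac{bW_x}{\Theta},\qquad
\Theta:=1-\frac{W_x}{R^2}\Big(\frac{v(y+xv)}{u}+(u-W)x\Big).
\end{equation}
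This system is odd in $(x,y)$, its linearization is \eqref{Hill}, and it is invariant under $(\varphi,y)\mapsto(-\varphi,-y)$. Let $T$ be the transition map from $\varphi=0$ to $\varphi=\pi$, and let $\mathsf R(x,y)=(x,-y)$. The return map to $\varphi=0$ is
\begin{equation}\label{ret}
f=\mathsf R\circ T^{-1}\circ\mathsf R\circ T.
\end{equation}
It preserves the area form $dy\wedge d(x/u)$.

Now set
$$
\tau=\tan\frac\varphi2,\qquad \fe=\frac{1-k^2}{1+k^2},\qquad B=14\beta(1+k^2).
$$
For $\Psi=(1+\tau^2)^{1/2}x$, equation \eqref{Hill} becomes
\begin{equation}\label{Heun}
\Psi_{\tau\tau}+Q\Psi=0,\qquad Q=\frac{3}{(1+\tau^2)^2}+\frac{B}{(1+\tau^2)(1+k^2\tau^2)}.
\end{equation}
Let $\hat\Lambda$ be the set of triples consisting of $B\in\C$, $k\in\C\setminus\{0,\pm1\}$, and a homotopy class of paths from $0$ to $\infty$ in $\mathbb P^1\setminus\{\pm i,\pm i/k\}$. It is a covering of the $(B,k)$-space. The physical parameters have $0<k<1$, and their path is the positive real axis.

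Let $\Lambda\subset\hat\Lambda$ be defined by $k^2\neq-1$ and $1+7\beta\neq0$. For $\lambda\in\Lambda$, the system \eqref{sys} is holomorphic near $x=y=0$ along the path. This defines $T$, and \eqref{ret} defines a holomorphic family of germs $f_\lambda$. We only use the component of $\Lambda$ containing the physical parameters, where $f_\lambda$ preserves $dy\wedge d(x/u)$ by analytic continuation.

At each end of the path, the reflection $\tau\mapsto-\tau$ induces an involution of the space of solutions of \eqref{Heun}, with eigenvalue $-1$ on the solution for which $x$ vanishes at that end. Call these involutions $M_1$ (at $0$) and $M_2$ (at $\infty$). They represent the two factors $\mathsf R$ in \eqref{ret}, and $\Delta=\operatorname{tr}M_1M_2$ is holomorphic on all of $\hat\Lambda$.

\subsection{The complex resonance curves}

Write $\tau_1=1/\tau$ and $\tau_2=k\tau$. A \emph{unit} is a nowhere vanishing holomorphic function.

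\begin{lem}\label{lem:plumb}
There are a neighborhood $\mathcal N$ of the strip $|\re\sigma|\leq1/2$ and a holomorphic map from $\{(\sigma,\ell):\sigma\in\mathcal N,\ \re\ell>0\}$ to $\hat\Lambda$ with the following properties, where $t=e^{-\ell}$.
\begin{itemize}
\item[(i)] The punctured $\tau$-sphere contains the annulus $\{z_1z_2=t,\ |z_1|,|z_2|<1\}$, which the path crosses along the segment $\zeta=\log z_1\in[0,-\ell]$. On it, $\Psi_\pm=\pm(d\tau/d\zeta)^{1/2}e^{\pm\sigma\zeta}$ solve \eqref{Heun}.
\item[(ii)] For $\sigma\neq0,\pm\frac12$, in the coordinates $a_-\Psi_-+a_+\Psi_+$ we have $M_1=M_\sigma(1)$ and $M_2=M_\sigma(e^{-\sigma\ell})$. In particular,
\begin{equation}\label{trace}
\Delta=2-4\sinh^2(\sigma\ell)\cot^2(\pi\sigma).
\end{equation}
\item[(iii)] The functions $B$ and $k$ are holomorphic in $(\sigma^2,t)$, including at $t=0$, where $B=\frac14-\sigma^2$. The quotients $\tau_j/z_j$ extend to units in $(\sigma,z_1,z_2)$ for $|z_1|,|z_2|<\frac12$, so $k/t$ is a unit near $t=0$. For fixed $r_0\in(0,\frac12)$, the part of the path before $z_1=r_0$, in the coordinate $\tau$, and the part after $z_2=r_0$, in the coordinate $1/\tau_2$, converge as $t\to0$ to compact paths in $\C\setminus\{\pm i\}$.
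\item[(iv)] If $\sigma^2$ and $\ell$ are real, then $B$ is real, $k>0$, and the path is the positive real axis.
\end{itemize}
\end{lem}

\begin{proof}
We build a sphere with a projective structure from the annulus and two strips. Consider the odd function
$$
\kappa(\zeta)=\log\frac{\sinh\sigma(i\pi/2-\zeta)}{\sinh\sigma(i\pi/2+\zeta)},\qquad\kappa(0)=0,
$$
near the segment $\zeta=i\phi$, $|\phi|<\pi/2$. It is holomorphic in $\sigma^2$. With $w=e^{2\sigma\zeta}$, we have
\begin{equation}\label{moeb}
e^{\kappa}=\frac{e^{i\pi\sigma}-w}{e^{i\pi\sigma}w-1}.
\end{equation}
For $\sigma=0$, formulas are understood as limits, and $\zeta$ replaces $w$.

If $|\re\sigma|\leq1/2$, then $|\sin\sigma l|^2=\sin^2(l\re\sigma)+\sinh^2(l\im\sigma)$ has positive derivative for $0<l<\pi$. Hence $\frac{d}{d\phi}\re\kappa(i\phi)<0$. This derivative tends to $-\infty$ at $\phi=\pm\pi/2$, so it remains negative for $\sigma$ in a neighborhood $\mathcal N$ of the strip. The curve $\kappa(i\phi)$ is therefore a graph over the whole real axis, and $\kappa$ maps the side $\re\zeta<0$ below it. For $d=1,2$, let $\Sigma_d$ be the closed strip between this curve and its translate by $(2d-1)\pi i$.

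Attach $\Sigma_2$ to the circle $|z_1|=1$, with $\pm i$ removed, by identifying $e^{i\phi}$ with $\kappa(i\phi)$ and $-e^{i\phi}$ with $(2d-1)\pi i-\kappa(i\phi)$. Attach $\Sigma_1$ to $|z_2|=1$ in the same way. We obtain a Riemann surface of genus zero with four ends. Denote the coordinate in the strips by $\kappa$ as well. By \eqref{moeb}, the charts $w$ on the annulus and $e^\kappa$ on the strips define a projective structure. It is invariant under the involution $z_j\mapsto-z_j$, $\kappa\mapsto(2d-1)\pi i-\kappa$, which fixes the centers of the two strips.

Consider the end at $z_j=i$ and the projective chart $\chi=e^{-\kappa}$. Write $\zeta'=i\pi/2-\log z_j$. The continuations of $\chi$ into the annulus from the two sides of the strip are
$$
i\sin\pi\sigma\,\coth\sigma\zeta'\mp\cos\pi\sigma .
$$
Thus $\chi$ tends to infinity at this end, its monodromy is a translation, and its argument changes by $(2d-1)\pi+\pi+o(1)$ on a loop around the end. Choose $c=\pm\cos(\pi\sigma)/(\pi i)$ to match the translation. Then $\chi=\mathfrak s^{-d}+c\log\mathfrak s$ defines a single-valued coordinate $\mathfrak s\sim\chi^{-1/d}$, which identifies the end with a punctured disk. In this coordinate, half the Schwarzian derivative of $\chi$ is $(1-d^2)/(4\mathfrak s^2)+O(1/\mathfrak s)$. The ends at $z_j=-i$ are symmetric to these.

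Filling in the punctures gives a sphere. All transition maps are holomorphic in $(\sigma^2,t)$, so these spheres form a holomorphic family. Let $\tau$ be the coordinate which is $0$ at the center of $\Sigma_2$, is $\infty$ at the center of $\Sigma_1$, and is $i$ at $z_1=-i$. It depends holomorphically on the parameters, and the involution is $\tau\mapsto-\tau$. Define $k$ by $\tau=i/k$ at $z_2=i$. Half the Schwarzian of the structure is an even rational function of $\tau$, of order $O(\tau^{-4})$ at infinity, with the poles just described. It therefore has the form $Q$ in \eqref{Heun}, and this defines $B$. The path runs vertically from the center of $\Sigma_2$ to $z_1=1$, then along $\zeta\in[0,-\ell]$, and then vertically to the center of $\Sigma_1$. This proves (i).

The involution of $\Sigma_d$ is $e^\kappa\mapsto-e^{-\kappa}$. As a M\"obius map it fixes $\pm i$, and the center of $\Sigma_d$ has $e^\kappa=(-1)^{d-1}i$. By \eqref{moeb}, $e^\kappa=\pm i$ means $w=\mathfrak t^{\pm1}$, where $\mathfrak t=(1+\sin\pi\sigma)/\cos\pi\sigma$. The solution $a_-\Psi_-+a_+\Psi_+$ vanishes where $w=a_-/a_+$. So $M_1$ has eigenvalue $\pm1$ on $(\mathfrak t^{\pm1},1)$. Along the path, $z_2^{2\sigma}=S^2/w$ with $S=e^{-\sigma\ell}$. So $M_2$ has eigenvalue $\pm1$ on $(S^2\mathfrak t^{\pm1},1)$. These are the matrices \eqref{MC}, and (ii) follows.

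For (iii), attach $\Sigma_2$ to the full disk $|z_1|\leq1$. Let $\tau^0$ be the coordinate on this sphere, normalized as before but with $\tau^0=\infty$ at $z_1=0$. As $t\to0$, the coordinate $\tau$ is a univalent function of $\tau^0$ on disks exhausting $\C$, and it fixes $0$ and $i$. Hence $\tau\to\tau^0$ locally uniformly. The same argument applies to $1/\tau_2$ on the other side. This proves the statement on paths. It also shows that $Q$ converges. The limit equation has the quotient of solutions $z_1^{2\sigma}$ at infinity, so $B\to\frac14-\sigma^2$.

By the maximum principle, $|\tau_j|$ is bounded on $|z_1|,|z_2|<\frac12$ by its maximum on $|z_j|=\frac12$. So $\tau_j$ extends holomorphically across $z_1z_2=0$. It has no zeros off the axes, and its restriction to the $z_j$-axis has only a simple zero at the origin. Thus $\tau_j/z_j$ is a unit.

Finally, for real $\sigma^2$ and $\ell$, the reflection $z_j\mapsto\bar z_j$, $\kappa\mapsto-\bar\kappa$ preserves the structure and fixes the path pointwise. It is $\tau\mapsto\bar\tau$. The points $z_1=-i$ and $z_2=i$ both lie to the left of the path, which gives (iv).
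\end{proof}

Fix $\rho$ as in Theorem \ref{thm2}, and let $s=|\sin\pi\rho|\in(0,1)$. By \eqref{trace}, the equation $\Delta=2\cos2\pi\rho$ becomes
\begin{equation}\label{level}
\sinh\gamma=\pm s\tan\pi\sigma,\qquad \gamma:=\sigma\ell .
\end{equation}
The function $\tan\pi\sigma$ maps $\Pi=\{0<\re\sigma<\frac12,\ \im\sigma>0\}$ onto the first quadrant. Let $g(\sigma)=\operatorname{arcsinh}(s\tan\pi\sigma)$ be the branch on $\Pi$ with $\re g>0$ and $0<\im g<\pi/2$. For integers $m\geq0$, define
$$
\mathcal L_m=\{(\sigma,\ell):\ \sigma\in\Pi,\ \sigma\ell=g(\sigma)+\pi im\}.
$$
On $\mathcal L_m$, both $\sigma$ and $\gamma$ lie in the first quadrant, so $\re\ell>0$.

\begin{lem}\label{lem:connect}
The closure of $\Gamma_\rho$ in $\hat\Lambda$ contains the image of $\mathcal L_m$ for arbitrarily large $m$.
\end{lem}

\begin{proof}
We continue solutions of \eqref{level} analytically within the domain of Lemma \ref{lem:plumb}, using $\sigma$ or $\gamma$ as local parameter. Their images stay in one irreducible component.

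(a) Let $\re\gamma$ be large and $|\im\gamma|\leq\pi(m+3)$. The equation $s\tan\pi\sigma=(-1)^m\sinh\gamma$ has a holomorphic solution $\sigma(\gamma)$ close to $1/2$, and $\re(\gamma/\sigma)>0$. The half-lines $\im\gamma=\pi m+\pi/4$ and $\im\gamma=\pi(m+2)+\pi/4$ lie in $\mathcal L_m$ and $\mathcal L_{m+2}$, respectively. So $\mathcal L_m$ continues to $\mathcal L_{m+2}$, and it suffices to reach one $\mathcal L_m$ from the real curve.

By Lemma \ref{lem:plumb}(iii) and (iv), $(\sigma^2,t)\mapsto(B,k)$ is a real local biholomorphism at $t=0$. By Proposition \ref{prop:known}(i), the end $\fe\to1$ of the real curve is thus the image of an arc on which $\sigma^2$ and $\ell$ are real, $\ell\to+\infty$, and $\sigma$ tends to $1/2$ or to $0$. In the first case, the arc lies on the piece (a) with $m=0$ or $m=1$.

(b) In the second case $\sigma$ is not real, since otherwise $|\sinh(\sigma\ell)\cot\pi\sigma|\to\infty$. So we may take $\sigma=i\varsigma$ with $\varsigma>0$. Then $\gamma=\pi im\pm g(\sigma)$, where $g(i\varsigma)=i\arcsin(s\tanh\pi\varsigma)$. With the plus sign we have $m\geq0$, and the arc continues into $\mathcal L_m$.

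With the minus sign we have $m\geq1$. Continue $\gamma=\pi im-g(\sigma)$ up the imaginary axis, where $\ell>0$. At a large height, move horizontally to $\re\sigma=1/2$. On this segment both $\gamma$ and $\sigma$ have argument close to $\pi/2$, so $\re\ell>0$. Then descend along $\sigma=\frac12+i\varsigma$, where
$$
\gamma=i\big(\pi m-\arcsin(s\coth\pi\varsigma)\big),\qquad \re\ell=|\gamma|\varsigma/|\sigma|^2>0.
$$
When $s\coth\pi\varsigma=1$, we reach $\gamma=i\pi(m-\frac12)$. There $\gamma$ is a local parameter on the curve. Decreasing $\im\gamma$ a little further leads to the branch $\gamma=\pi i(m-1)+g(\sigma)$, which continues into $\mathcal L_{m-1}$.
\end{proof}

\subsection{The rescaling limit}

Put $\hat y=\tau y$. Since $k=\tau_1\tau_2$, we can write $u=\tau_1^2\hat u$ and $v=-\tau_1\hat v$ with
$$
\hat v=\frac{2R}{1+\tau_1^2},\qquad \hat u=\hat v+\frac{\hat y^2/b+4\tau_2^2(1+k^2)^{-2}}{W+R}.
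$$
Then \eqref{sys} becomes
\begin{equation}\label{neck}
\frac{dx}{d\log\tau}=\frac{2(\hat y-x\hat v)}{(1+\tau_1^2)\,\hat u\,\Theta},\qquad
\frac{d\hat y}{d\log\tau}=\hat y+\frac{2bW_x}{(1+\tau_1^2)\,\Theta}.
\end{equation}
In $\Theta$ we have $v(y+xv)/u=-\hat v(\hat y-x\hat v)/\hat u$. So the right-hand sides of \eqref{neck} are holomorphic in $(x,\hat y,\tau_1,\tau_2)$ near the origin.

Let $\sigma$ be close to $\sigma_n$, and put $\nu_\pm=\frac12\pm\sigma$. By Lemma \ref{lem:plumb}(i) and (iii), the solutions $\Psi_\pm$ give a fundamental matrix of the linear part of \eqref{neck} of the form $G\operatorname{diag}(z_1^{\nu_-},z_1^{\nu_+})$. Here $G=G(\sigma,z_1,z_2)$ is holomorphic. It is invertible at $z_1=z_2=0$, where its columns are eigenvectors for distinct eigenvalues. In the coordinates $\xi=(\xi_-,\xi_+)=G^{-1}(x,\hat y)$, we get
$$
d\xi_\pm/d\zeta=\nu_\pm\xi_\pm+O(|\xi|^3).
$$
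The remainder is odd in $\xi$ and holomorphic in all variables for $|z_1|,|z_2|\leq r_0$, with $r_0>0$ fixed.

At $\sigma=\sigma_n$ there is a resonance $\nu_+=n\nu_-$. The divisors $j\nu_--\nu_+$ with $j<n$ do not vanish. Hence a substitution $\tilde\xi_+=\xi_+-P_\sigma(\xi_-)$, with an odd polynomial $P_\sigma=O(\xi_-^3)$ holomorphic in $\sigma$, gives
\begin{equation}\label{dulac}
\frac{d\tilde\xi_+}{d\zeta}=\nu_+\tilde\xi_++\mathfrak c(\sigma)\,\xi_-^n+O\big(|\tilde\xi_+||\xi|^2+|\xi_-|^{n+2}+(|z_1|+|z_2|)|\xi|^3\big).
\end{equation}
The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:prime}
If $n\neq7$ is an odd prime, then $\mathfrak c(\sigma_n)\neq0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm2}]
For small $\epsilon>0$, choose $\sigma\in\Pi$ so that
$$
\eta:=n\nu_--\nu_+=(n+1)(\sigma_n-\sigma)=\epsilon(1-i).
$$
Take $(\sigma,\ell)\in\mathcal L_m$, with $m$ as in Lemma \ref{lem:connect}. For fixed $\epsilon$, we have $\re\ell\to+\infty$ and $|\ell|=O(\re\ell)$ as $m\to\infty$. Put $L=\frac13\re\ell$, and choose $m=m(\epsilon)$ so large that $L\geq1/\epsilon$ and $|\ell|e^{-\epsilon L}\leq\epsilon$. The corresponding point lies on $\Gamma_\rho$. As $\epsilon\to0$, we have $e^{-2\sigma\ell}=e^{-2g(\sigma)}\to S_n^2$. All constants below are independent of $\epsilon$.

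Choose $\varrho$ with $\varrho^{n-1}=-\eta/\mathfrak c(\sigma)$, so that $\varrho\to0$. Along the whole path, write $(x,y)$ as the value of the linear solution with coefficients $\varrho(a_-,a_+)$ in the basis $\Psi_\pm$. This is a linear change of coordinates at each point of the path. By \eqref{ret} and Lemma \ref{lem:plumb}(ii), it gives
$$
f=M_\sigma(1)\circ T^{-1}\circ M_\sigma(e^{-\sigma\ell})\circ T .
$$
It suffices to prove that $T\to C_n$ locally uniformly on $\C^2$, since then also $T^{-1}\to C_n^{-1}$.

Let $\zeta_0=\log r_0$. Between $z_1=r_0$ and $z_2=r_0$, deform the path to the real segment $[\zeta_0,-L]$ followed by the segment $[-L,-\ell-\zeta_0]$. On this part $\xi_\pm=\varrho z_1^{\nu_\pm}a_\pm$. Define $\tilde a_+$ by $\tilde\xi_+=\varrho z_1^{\nu_+}\tilde a_+$. As long as $(a_-,\tilde a_+)$ stays in a given bounded set, \eqref{dulac} yields
\begin{equation}\label{aeq}
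\frac{da_-}{d\zeta}=O(|\varrho|^2E),\qquad \frac{d\tilde a_+}{d\zeta}=-\eta e^{\eta\zeta}a_-^n+O(|\varrho|^2E),
\end{equation}
where $Z=\max(|z_1^{\nu_-}|,|z_1^{\nu_+}|)$ and
$$
E=Z^3|z_1^{-\nu_-}|+|z_1^{\eta+2\nu_-}|+(|z_1|+|z_2|)Z^3|z_1^{-\nu_+}|.
$$

On the first segment, $Z=|z_1^{\nu_-}|$ and $|z_2/z_1|\leq e^{-L}$. Hence $E=O(e^{2\zeta/(n+1)}+e^{-L})$, and the integral of $E$ is bounded. Moreover,
$$
\int_{\zeta_0}^{-L}-\eta e^{\eta\zeta}\,d\zeta=e^{\eta\zeta_0}-e^{-\eta L}\to1,\qquad \int_{-L}^{\zeta_0}|\eta e^{\eta\zeta}|\,d\zeta\leq\sqrt2 .
$$
On the second segment, $Z$, $E$ and $|e^{\eta\zeta}|$ are convex. At its initial point they are $O(e^{-\epsilon L})$. At its final point, both $|z_1^{\nu_\pm}|$ are comparable to $e^{-3L/2}$, because $\re(\sigma\ell)$ is bounded. So the same bound holds there, and hence on the whole segment. The integrals of $E$ and $|e^{\eta\zeta}|$ over it are $O(|\ell|e^{-\epsilon L})=O(\epsilon)$.

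It follows from \eqref{aeq} that $a_-$ changes by $o(1)$, and that $\tilde a_+$ changes by at most $\sqrt2|a_-|^n+o(1)$. In particular, solutions starting in a bounded set remain bounded, and $\xi$ remains small. The total change of $\tilde a_+$ is $a_-^n+o(1)$. At $z_1=r_0$ and at $z_2=r_0$, we have $\tilde a_+-a_+=O(\varrho^2)$.

It remains to treat the initial and final parts of the path. On the initial part, \eqref{sys} is holomorphic in $(x,y,\tau)$, uniformly as $k\to0$. On the final part the same holds in the variables $(x,y/k,1/\tau_2)$. Indeed, $v/k$, $u/k^2$ and $d\varphi/k$ are holomorphic there, and $u/k^2=2(1+\tau_2^{-2})\neq0$ at $k=0$ along the Euler orbit. By Lemma \ref{lem:plumb}(iii), both parts converge to compact paths. On each, the fundamental matrix and its inverse are bounded, after removing a scalar factor $e^{-3L/2}$ on the final part. The nonlinear terms are cubic, so $(a_-,a_+)$ changes by $O(\varrho^2)$. Thus $T\to C_n$.
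\end{proof}

\section{Proof of Theorem \ref{thm3}}

We first check that the maps $F_n$ supply the hypotheses of Theorem \ref{thm1}.

\begin{lem}\label{lem:check}
Let $\rho=p/q>2$ be a reduced fraction such that $q-1$ is a prime larger than $7$. Then $\Gamma_\rho$ satisfies (i), (ii) and (iii) of Theorem \ref{thm1}.
\end{lem}

\begin{proof}
Let $n=3$ or $n=q-1$. Write $\sigma=\sigma_n$, $S=S_n$, $M_1=M_\sigma(1)$ and $M_2=M_\sigma(S)$. The real matrix $M_1M_2$ has eigenvalues $\mu_0^{\pm1}$. Its eigenvectors are $(w,1)$, where
$$
w^2-(1+S^2)\cos(\pi\sigma)\,w+S^2=0.
$$
The roots are not real, so $|w|=S<1$. Fix one eigenvector $e=(w,1)$. Then $M_2e$ is an eigenvector for the inverse eigenvalue, and its first coordinate is
$$
w'=\frac{w}{\sin\pi\sigma}\Big(1-\frac{S^2\cos\pi\sigma}{w}\Big).
$$
Since $|S^2\cos(\pi\sigma)/w|=S\sin\frac{\pi}{n+1}<\sin\frac\pi{n+1}$, we have
\begin{equation}\label{arg}
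w'\neq0,\qquad |\arg(w'/w)|<\frac{\pi}{n+1}.
\end{equation}

The shear $C_n$ is the time-one map of a Hamiltonian $\mathcal H$ proportional to $a_-^{n+1}$. As $M_2$ is an anti-symplectic involution, $M_2C_n^{-1}M_2$ is the time-one map of $\mathcal H\circ M_2$. Up to terms of degree greater than $n$, the map $F_n$ is therefore $M_1M_2$ composed with the time-one map of $\mathcal H+\mathcal H\circ M_2$. In the coordinates $Xe+YM_2e$, this Hamiltonian is proportional to
$$
(wX+w'Y)^{n+1}+(w'X+wY)^{n+1}.
$$
There are no nonlinear terms of lower degree, so normalization does not change its resonant coefficients. For $n=3$, the coefficient of $X^2Y^2$ is $12w^2w'^2\neq0$, so $F_3$ has $a\neq0$. For $n=q-1$, the coefficients of $X^q$ and $Y^q$ equal $w^q+w'^q$, which is non-zero by \eqref{arg}. So $F_{q-1}$ has $c_+c_-\neq0$. Both conditions are open, and Theorem \ref{thm2} gives (i) and (ii).

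Neither $M_1$ nor $M_2$ preserves the direction $a_-=0$ of the shear $C_3$. Thus $F_3$ is a cyclically reduced word in affine and elementary automorphisms. By Friedland and Milnor \cite{FM}, such a map is conjugate to a composition of generalized H\'enon maps, and the union of its bounded full orbits is compact. Hence a large closed ball $N$ isolates $F_3$.

The ball $N$ also isolates every holomorphic map sufficiently close to $F_3$ near $N$. Otherwise, a limit of orbits would give a full orbit of $F_3$ in $N$ meeting $\partial N$. By Theorem \ref{thm2}, a linear image of $N$ isolates $f_{\lambda_1}$ for some $\lambda_1\in\Gamma_\rho$. This extension of $f_{\lambda_1}$ is obtained by integrating \eqref{sys} along a compact path, so it depends continuously on $\lambda$ near $\lambda_1$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $\mathcal Q$ be the set of fractions in Lemma \ref{lem:check}. It is dense in $(2,\infty)$, since the reduced fractions with denominator $q$ become equidistributed as $q\to\infty$. For $\rho\in\mathcal Q$, the function $\beta$ is non-constant on the real curve $\mathcal I=\{\rho_{\beta,\fe}=\rho\}$, because its limits at $\fe=0$ and $\fe=1$ differ by Proposition \ref{prop:known}. So Theorem \ref{thm1} applies. Let $\mathcal B$ be the set of $\beta$-coordinates in $(0,1)$ of the exceptional points, for all $\rho\in\mathcal Q$. This set is countable.

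Fix $\beta\in(0,1)\setminus\mathcal B$. The function $\fe\mapsto\rho_{\beta,\fe}$ is not constant on any interval in $\mathcal S_\beta$. Indeed, $\Delta=2\cos2\pi\rho_{\beta,\fe}$ on $\mathcal S_\beta$. If this were constant on an interval, it would be constant on $[0,1)$ by analyticity. Then $\rho_{\beta,\fe}$ would be constant too, contrary to Proposition \ref{prop:known}(ii). Hence the values $\fe_0$ with $\rho_{\beta,\fe_0}\in\mathcal Q$ are dense in $\mathcal S_\beta$, and none of them is exceptional.

For $j\geq1$, let $\mathcal O_j$ be the set of $\fe\in\mathcal S_\beta$ for which there is a horseshoe within distance less than $1/j$ of $\zeta_e$. This set is open because horseshoes persist, and it is dense by Theorem \ref{thm1}. The sets $\mathcal O_1$ and $\bigcap_j\mathcal O_j$ give (i) and (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
We claim that $\rho_{\beta,\fe}<9/2$ whenever $\beta^2+\fe^2<1$. If $\beta<1/56$, apply Proposition \ref{prop:known}(i) to the level $11/4$. It gives $\rho_{\beta,\fe}\leq11/4$ for $\fe$ near $1$, and hence for all $\fe$ by monotonicity.

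If $\beta\geq1/56$, let $\Omega=1+7\beta/(1+\fe\cos\varphi)$. Its mean value is $1+7\beta/\sqrt{1-\fe^2}<8$, and
$$
1\leq\Omega\leq1+14\beta/(1-\fe^2)\leq1+14/\beta\leq785.
$$
The Pr\"ufer angle $\phi$ of \eqref{Hill}, defined by $\tan\phi=\sqrt\Omega\,x/x'$, satisfies $\phi'=\sqrt\Omega+\frac{\Omega'}{4\Omega}\sin2\phi$. Therefore
$$
\rho_{\beta,\fe}-1\leq\sqrt8+\frac{\log785}{4\pi}<\frac72,
$$
which proves the claim.

So only the tongues $\rho_{\beta,\fe}=5/2$ and $\rho_{\beta,\fe}=7/2$ can meet the compact region. By Proposition \ref{prop:known}(ii), each of them meets a line $\beta=\mathrm{const}$ in a possibly empty interval of positive $\fe$, bounded away from $0$. For $\beta\geq3/4$ the same proposition gives $\rho_{\beta,\fe}>7/2$, so both intervals are empty. A horseshoe forces positive entropy, and its existence is an open condition on $(\beta,\fe)$. The corollary now follows from Theorem \ref{thm3}(i).
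\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:prime}}\label{app}

At $\sigma=\sigma_n$ and $z_1=z_2=0$, we have $14\beta=\nu_+\nu_-=n/(n+1)^2$. The system \eqref{neck} is then autonomous, with $R=W$, $\hat v=2W$ and $\hat u=2W+\hat y^2/(2bW)$. Put $x=\sqrt b\tan\vartheta$ and $\hat y=2W\sqrt b\tan\psi$, so that $\vartheta$ and $\psi$ are the polar angles of $(r,z)$ and $(p_r,p_z)$. Up to a change of time, the system becomes
$$
\dot\vartheta=2U\sin(\psi-\vartheta),\qquad \dot\psi=U\sin(\psi-\vartheta)+U_\vartheta\cos(\psi-\vartheta),\qquad U:=W/\cos\vartheta .
$$
This is the flow on McGehee's triple collision manifold, see \cite{Moeckel}. The function $\Phi=\sqrt U\cos(\psi-\vartheta)$ satisfies $\dot\Phi=U^{3/2}\sin^2(\psi-\vartheta)$.

Suppose that $\mathfrak c(\sigma_n)=0$. By \eqref{dulac}, the odd curve $\tilde\xi_+=0$ is then invariant up to an error $O(\vartheta^{n+2})$. It is tangent to the direction $\psi-\vartheta=-\nu_-\vartheta/2$, where $\nu_-=1/(n+1)$. Restrict $\Phi$ to this curve. Since $\partial_\psi\Phi=O(\vartheta)$, we obtain an even function with $d\Phi/d\vartheta=\frac12\sqrt U\sin(\psi-\vartheta)+O(\vartheta^{n+2})$. Thus $\Phi^2+4(d\Phi/d\vartheta)^2=U+O(\vartheta^{n+3})$.

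Put $X=\sin^2(\vartheta/2)$ and $N=(n+1)/2$, and write $\Phi=\sum\Phi_jX^j$. Then
\begin{equation}\label{HJ}
\Phi^2+4X(1-X)\Phi_X^2\equiv U \pmod{X^{N+1}},\qquad \Phi_0=1,\quad \Phi_1=-\frac1{2(n+1)},
\end{equation}
where
$$
U=\frac{\beta}{1-2X}+(1-\beta)\Big(1+\frac{32\beta X(1-X)}{1-\beta}\Big)^{-1/2}.
$$

We work in the ring $\Z_{(n)}$ of rational numbers with denominator prime to $n$. Since $n\neq2,7$, the number $\beta$ is $n$ times an invertible element. The coefficients of $U$ lie in $\Z_{(n)}$, and
$$
U\equiv1+\beta U_1\pmod{n^2},\qquad U_1=\frac1{1-2X}-1-16X(1-X).
$$
For $2\leq j\leq N$, the coefficient of $X^j$ in \eqref{HJ} expresses $\frac{2(n+1-2j)}{n+1}\Phi_j$ as a polynomial over $\Z_{(n)}$ in $\Phi_1,\dots,\Phi_{j-1}$.

For $j<N$ this factor is invertible, so $\Phi_j\in\Z_{(n)}$. The series $\Phi^0=\sqrt{1-X}$ solves the differential equation in \eqref{HJ} with $U=1$, and $\Phi^0_1\equiv\Phi_1\pmod n$. By induction, $\Phi_j\equiv\Phi_j^0\pmod n$ for $j<N$.

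For $j=N$ the factor vanishes, so we may replace $\Phi_N$ by $\Phi^0_N$ without affecting \eqref{HJ}. Then $\Phi\equiv\Phi^0+\beta V\pmod{X^{N+1}}$ for a polynomial $V$ over $\Z_{(n)}$. Substituting in \eqref{HJ} and dividing by $\beta$, we find
$$
2\sqrt{1-X}\,(V-2XV_X)\equiv U_1\pmod{n,\ X^{N+1}}.
$$
The coefficient of $X^N$ in $V-2XV_X$ is $-nV_N$. Hence the coefficient of $X^N$ in $(1-X)^{-1/2}U_1$ is divisible by $n$.

On the other hand, $N<n$ and $N-1\equiv-1/2\pmod n$. So $(1-X)^{-1/2}\equiv(1-X)^{N-1}$ modulo $n$ and $X^{N+1}$. The coefficient in question is therefore congruent to
$$
\sum_{j=0}^{N-1}\binom{N-1}{j}(-1)^j2^{N-j}+16N(-1)^N\equiv2+8(-1)^N\pmod n .
$$
This equals $10$ if $n\equiv3\pmod4$, and $-6$ if $n\equiv1\pmod4$. In neither case is it divisible by $n$. This contradiction proves the lemma. \qed

\end{document}
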